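\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sr}{sr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Nuclear dimension and the homotopy of Cuntz comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a$ and $b$ be positive elements of a C$^*$-algebra of nuclear dimension $n$. Suppose that $a$ is strictly smaller than $b$ on traces, and that their ranks differ by at least $g$ in the irreducible representations not vanishing on $a$. It is proved that the space of proper embeddings between the associated Hilbert modules is $(2g-n)$-connected, and that families of embeddings lift from quotients in the same range. The range is optimal. In the lowest degree, this replaces Robert's $n$-comparison by exactly implemented $\lfloor n/4\rfloor$-comparison. Applications are given to cancellation in the Cuntz semigroup, to unitary groups, and to the stable rank.
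\end{abstract}

\maketitle

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ1} extends covering dimension from spaces to C$^*$-algebras. In \cite{Rob}, Robert proves that nuclear dimension $n$ implies $n$-comparison in the Cuntz semigroup. The model for this is the fact that a vector bundle over an $n$-dimensional compact space embeds in any bundle of sufficiently larger rank. For bundles much more is true: if the ranks differ by $g$, then the space of all embeddings is $(2g-n)$-connected. Cancellation and the stability of unitary groups come from this stronger statement.

The main result of this paper is that the stronger statement holds, with the same constant, for positive elements of any C$^*$-algebra of nuclear dimension $n$. The algebra need not be simple, separable, finite, or free of elementary subquotients.

The property of $n$-comparison goes back to Toms and Winter \cite{TW} and to Ortega, Perera and R\o rdam \cite{OPR}. Better comparison results are available at two extremes. For recursive subhomogeneous algebras, a rank gap of $(n-1)/2$ suffices. This is due to Phillips for projections \cite{Phi}, to Toms for Cuntz comparison \cite{Toms}, and to Robert and Tikuisis for embeddings of Hilbert modules \cite{RT1}. The last paper also extends embeddings from closed subsets in the commutative case, and is the closest precedent for Theorem \ref{main}. At the other extreme, finite nuclear dimension implies $0$-comparison if the algebra is sufficiently noncommutative. See Winter \cite{Win} and R\o rdam \cite{Ror2} for simple algebras, Robert and Tikuisis \cite{RT2} for non-simple ones, and Antoine, Perera, Thiel and Vilalta \cite{APTV} for all algebras with the Global Glimm Property.

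Let us fix the definitions. We write c.p.c.\ for completely positive and contractive.

\begin{definition}[\cite{WZ1}]\label{nd}
A C$^*$-algebra $A$ has nuclear dimension at most $n$ if for $i=0,\dots,n$ there are nets of finite dimensional C$^*$-algebras $F^i_\lambda$, c.p.c.\ maps $\psi^i_\lambda\colon A\to F^i_\lambda$, and c.p.c.\ order $0$ maps $\phi^i_\lambda\colon F^i_\lambda\to A$, with $\sum_{i=0}^n\phi^i_\lambda\psi^i_\lambda(a)\to a$ for every $a\in A$.
\end{definition}

For $x,y$ in the Cuntz semigroup $Cu(A)$ (see \cite{CEI}), $x\leq_s y$ means that $(k+1)x\leq ky$ for some $k$. One says that $Cu(A)$ has $m$-comparison if $x\leq y_0+\dots+y_m$ whenever $x\leq_s y_i$ for all $i$. We denote by $\her(b)$ the hereditary subalgebra generated by $b$.

\begin{definition}
A positive multiplier $h$ of a C$^*$-algebra $B$ is nowhere invertible if $\pi(h)$ is non-invertible for every irreducible representation $\pi$ of $B$. For $a,b\in(A\otimes\K)^+$, let
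\[
\Emb(a,b)=\{v\in A\otimes\K : v^*v=a \text{ and } vv^* \text{ is a nowhere invertible element of }\her(b)\},
\]
with the norm topology.
\end{definition}

Each $v\in\Emb(a,b)$ defines an isometric embedding $a^{1/2}\xi\mapsto v\xi$ of the Hilbert module generated by $a$ in the one generated by $b$. In particular it shows that $[a]\leq[b]$. In the theorem below, nowhere invertibility is automatic unless $\her(b)$ has a unital purely infinite simple quotient, and in general it cannot be omitted (Remark \ref{pi}). As usual, $(-1)$-connected means non-empty.

\begin{theorem}\label{main}
Let $A$ have nuclear dimension at most $n$. Let $a,b\in(A\otimes\K)^+$ satisfy $[(a-\epsilon)_+]\leq_s[b]$ for all $\epsilon>0$, and let $g\geq0$ be an integer.

(i) Suppose that
\begin{equation}\label{gap}
\rank\pi(a)+g\leq\rank\pi(b)
\end{equation}
for every irreducible representation $\pi$ of $A\otimes\K$ with $\pi(a)\neq0$ and $\rank\pi(b)<\infty$. Then $\Emb(a,b)$ is $(2g-n)$-connected.

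(ii) Suppose that \eqref{gap} is known only for those such $\pi$ that do not vanish on a given ideal $I$ of $A\otimes\K$. Let $\bar a,\bar b$ be the images of $a,b$ modulo $I$, and let $0\leq j\leq 2g-n+1$. Given a continuous map from the ball $B^j$ to $\Emb(\bar a,\bar b)$, every continuous lift $\partial B^j\to\Emb(a,b)$ of its boundary values extends to a continuous lift $B^j\to\Emb(a,b)$.
\end{theorem}

The hypothesis involving $\leq_s$ is a condition on traces. It holds if $a$ is in the ideal generated by $b$ and $d_\tau(a)<1$ for all lower semicontinuous $2$-quasitraces with $d_\tau(b)=1$ (see \cite[Section 3]{APTV}). If $\her(b)$ has no finite dimensional irreducible representations, then $g$ is arbitrary and $\Emb(a,b)$ is weakly contractible. In the situation of Robert's theorem we obtain the following.

\begin{corollary}\label{mcomp}
Let $A$ have nuclear dimension at most $n$. If $[a]\leq_s[b_i]$ for $i=0,\dots,m$, then $\Emb(a,b_0\oplus\dots\oplus b_m)$ is $(4m+2-n)$-connected. In particular, $Cu(A)$ has $\lfloor n/4\rfloor$-comparison.
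\end{corollary}

Section 2 contains the proof of Theorem \ref{main} and examples showing that $2g-n$ and $\lfloor n/4\rfloor$ are optimal. Section 3 deals with cancellation in $Cu(A)$, unitary groups, and the stable rank.

\section{Proof of Theorem \ref{main}}

The proof has two parts. We first deduce from Robert's theorem that a class which is very small on traces is dominated by a single large class (Proposition \ref{alpha}). We then correct the absolute value of an operator by placing very small pieces, one at a time, in its approximate cokernel (Proposition \ref{lift}). Only the representations of small dimension escape this procedure, and they are handled by general position.

\emph{Notation convention.} Ideals are closed and two-sided, and $\Irr(A)$ is the spectrum of $A$. Recall that $\pi\mapsto\|\pi(h)\|$ is lower semicontinuous on $\Irr(A)$ for $h\in M(A)$, and that $\{\pi:\|\pi(h)\|\geq t\}$ is compact for $h\in A$ and $t>0$. A functional is a map $Cu(A)\to[0,\infty]$ preserving $0$, sums, order, and suprema of increasing sequences. An example is $[a]\mapsto\rank\pi(a)$. We write $\widehat x$ for the function $\rho\mapsto\rho(x)$ on functionals, and $\widehat a$ for $\widehat{[a]}$. Compact containment is denoted by $\ll$, and $\infty x=\sup_k kx$. Thus $[a]\leq\infty[b]$ exactly when $a$ is in the ideal generated by $b$.

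We use the following results.
\begin{enumerate}
\item[(F1)] Nuclear dimension does not increase on passing to quotients, hereditary subalgebras, or stabilizations. It remains finite on tensoring with $C(B^j)$. For $K$ compact Hausdorff, $\dim K$ is at most the nuclear dimension of $C(K)$ \cite[Section 2]{WZ1}.
\item[(F2)] If $A$ has nuclear dimension at most $n$ and $2\widehat x\leq\widehat y_i$ for $i=0,\dots,n$, then $x\leq\sum_i y_i$. This is the tracial form of Robert's theorem \cite{Rob}.
\item[(F3)] If $[a]\leq[b]$ and $\epsilon>0$, then $(a-\epsilon)_+=v^*v$ for some $v$ with $vv^*\in\her(b)$ \cite{Ror1}.
\item[(F4)] A c.p.c.\ order $0$ map $\phi\colon F\to A$, with $F$ finite dimensional, has the form $\phi(1)\sigma(\cdot)$ for a $*$-homomorphism $\sigma\colon F\to A^{**}$ commuting with $\phi(1)$ \cite{WZ2}.
\end{enumerate}

\begin{lemma}\label{room}
Let $b\in A^+$, $B=\her(b)$, $h\in M(B)^+$ and $\delta>0$. Set
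\[
r=r_\delta(h)=(\delta-h)_+b(\delta-h)_+,\qquad s=s_\delta(h)=(h-\tfrac\delta2)_+b(h-\tfrac\delta2)_+ .
\]

(i) We have $[b]\leq[r]+[s]$ and $r(h-\delta)_+=0$. Also $\|uh\|\leq\delta$ for every contraction $u\in\her(r)$.

(ii) If $h$ is nowhere invertible, then $r$ is full in $B$. If moreover $\widehat s\leq\gamma\widehat b$ with $\gamma<1$, and either $h\in B$ or $[s]\ll\infty[b]$, then $(1-\gamma)\widehat b\leq\widehat r$.
\end{lemma}

\begin{proof}
(i) The first assertion holds because $(\delta-h)_+^2+(h-\frac\delta2)_+^2$ is invertible in $M(B)$. The others follow from functional calculus.

(ii) For $\pi\in\Irr(B)$, the operator $\pi(b)$ is injective and $\pi((\delta-h)_+)\neq0$. So $r$ is full. If $h\in B$, then $[s]\leq[(h-\frac\delta2)_+]\ll[b]$. In both cases, therefore, $[s]\ll\infty[r]$, and $[s]\leq L[r]$ for some $L$. A functional $\rho$ that is finite on $[r]$ is then finite on $[s]$ and on $[b]$. So we may subtract in $\rho([b])\leq\rho([r])+\gamma\rho([b])$.
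\end{proof}

The next lemma produces almost full orthogonal elements. Such elements are obtained in \cite{RT2} in the absence of purely infinite simple quotients. To allow these quotients, we use a norm estimate in place of an estimate on traces.

\begin{lemma}\label{noninv}
Let $B$ have nuclear dimension at most $n$, and let $c\in B^+$ and $\epsilon>0$. Suppose that every $\pi\in\Irr(B)$ with $\pi(c)\neq0$ has dimension greater than $(n+2)^3$. Then there is a nowhere invertible $f\in B^+$ with $[f]\leq[c]$ and $[(c-\epsilon)_+]\leq\infty[f]$.
\end{lemma}

\begin{proof}
Put $\delta=(n+2)^{-2}$ and $N=(n+2)^3+1$. Let $K$ be the compact set $\{\pi:\|\pi(c)\|\geq\epsilon/2\}$. Let $e\in C^*(c)$ be a positive contraction given by a function that is $0$ on $[0,\epsilon/2]$ and $1$ on $[\epsilon,\infty)$.

For $\pi\in K$, choose orthonormal vectors $\xi_1,\dots,\xi_N$. Apply Kaplansky's density theorem to the contractive column of operators $\xi\mapsto\langle\xi,\xi_k\rangle\xi_1$. It gives $w_1,\dots,w_N\in B$ with
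\begin{equation}\label{col}
\Big\|\sum_k w_k^*w_k\Big\|\leq1,\qquad\Big\|\pi\Big(\sum_k w_kw_k^*\Big)\Big\|>N-1.
\end{equation}
By compactness, a finite set $\Omega$ of such columns serves all $\pi\in K$.

Take maps as in Definition \ref{nd}. Let $P^i_\lambda\in F^i_\lambda$ be a projection that, in each simple summand, has rank one and projects onto an eigenvector for the largest eigenvalue of $\psi^i_\lambda(e)$. Set
\[
f_\lambda=\sum_{i=0}^n\phi^i_\lambda\big(\psi^i_\lambda(e)P^i_\lambda\psi^i_\lambda(e)\big).
\]
We show that $f=(f_\lambda-\delta)_+$ works for large $\lambda$.

Since $\psi^i_\lambda(e)^2\leq\psi^i_\lambda(e^2)$, eventually $f_\lambda\leq e^2+\delta$. Then $f^3\leq fe^2f$, and so $[f]\leq[e]\leq[c]$.

Suppose that $\|\sum_i\phi^i_\lambda\psi^i_\lambda(e)-e\|<1/(n+2)$. If $\pi((c-\epsilon)_+)\neq0$, then $\|\pi(e)\|=1$, whence $\|\pi\phi^i_\lambda\psi^i_\lambda(e)\|>1/(n+2)$ for some $i$. By (F4), $\pi\phi^i_\lambda$ has orthogonal ranges on distinct simple summands, and on each summand it multiplies all norms by a constant $\kappa\leq1$. So on some summand $\kappa t>1/(n+2)$, where $t$ is the norm of $\psi^i_\lambda(e)$ in that summand. Then $\|\pi(f_\lambda)\|\geq\kappa t^2>\delta$, so $\pi(f)\neq0$. This proves that $[(c-\epsilon)_+]\leq\infty[f]$.

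It remains to see that $f$ is nowhere invertible. We use a multiplicative domain argument (cf.\ \cite{KW}). Write $\theta_i=\phi^i_\lambda\psi^i_\lambda$, and for $w\in B$ put
\[
T_i=\theta_i(we^2w^*)-w\theta_i(e^2w^*)-\theta_i(we^2)w^*+w\theta_i(e^2)w^*.
\]
If $\theta_i=V^*\varrho(\cdot)V$ is a Stinespring dilation, then $T_i=XX^*$ for $X=V^*\varrho(we)-wV^*\varrho(e)$. As $\sum_iT_i\to0$, we get $\theta_i(we)-w\theta_i(e)=XV\to0$. By (F4), it follows that
\[
wf_\lambda w^*-\sum_i\phi^i_\lambda\big(\psi^i_\lambda(we)P^i_\lambda\psi^i_\lambda(we)^*\big)\to0.
\]
Let $(w_k)\in\Omega$. In each simple summand, the norm of $\sum_k\psi^i_\lambda(w_ke)P^i_\lambda\psi^i_\lambda(w_ke)^*$ is at most its unnormalized trace. Since $P^i_\lambda$ has rank one there, this trace is at most
\[
\Big\|\sum_k\psi^i_\lambda(w_ke)^*\psi^i_\lambda(w_ke)\Big\|\leq\Big\|\psi^i_\lambda\Big(\sum_k ew_k^*w_ke\Big)\Big\|\leq1.
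\]
So eventually $\|\sum_kw_kf_\lambda w_k^*\|\leq n+2$ for all $(w_k)\in\Omega$. If $\pi\in K$ and $\pi(f)$ were invertible, then $\pi(f_\lambda)\geq\delta$, and \eqref{col} would give $n+2>\delta(N-1)=n+2$. If $\pi\notin K$, then $\pi(e)=0$ and so $\pi(f)=0$.
\end{proof}

The conclusion of the next proposition is a form of the $\alpha$-comparison of Kirchberg and R\o rdam \cite{KR}. For traceless algebras it amounts to pure infiniteness, which also follows from \cite[Section 5]{WZ1} and \cite{OAI}.

\begin{proposition}\label{alpha}
Let $A$ have nuclear dimension at most $n$. Put $\beta=4(n+2)^3$ and $\alpha=2\beta^n$. If $x,y\in Cu(A)$ and $\alpha\widehat x\leq\widehat y$, then $x\leq y$.
\end{proposition}

\begin{proof}
We may assume that $A$ is stable. Let us first note:
\begin{itemize}
\item[($*$)] if $z'\ll z$ and $2\widehat z\leq\widehat b$, then there are $c\in\her(b)^+$ and $\epsilon>0$ with $[c]\leq(n+1)z$ and $z'\leq(n+1)[(c-\epsilon)_+]$.
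\end{itemize}
Indeed, write $z=[d]$ and choose $\eta>0$ with $z'\ll[(d-\eta)_+]$. By (F2), $z\leq(n+1)[b]$. By (F3), $(d-\eta)_+=\sum_{i=0}^nv_i^*v_i$ with $v_iv_i^*\in\her(b)$. Take $c=\sum_iv_iv_i^*$.

We claim that if $M\geq1$ is an integer, $\beta M\widehat x\leq\widehat y$, and $x'\ll x$, then there are $y_0,y_1$ with
\[
y_0+y_1\leq y,\qquad M\widehat{x'}\leq\widehat y_0,\qquad M\widehat{x'}\leq\widehat y_1.
\]
Write $y=[b]$ and choose $x'\ll x_1\ll x_2\ll x$. Apply ($*$) to $x_2\ll x$ and $b$ to get $c$. If $\pi(c)\neq0$, then $x$ has rank at least $1$ at $\pi$, so $\rank\pi(b)\geq\beta$. Lemma \ref{noninv} gives a nowhere invertible element $f$ of $\her(b)$ with $[f]\leq(n+1)x$ and $x_2\leq\infty[f]$. Choose $L$ and $\delta>0$ with $x_1\leq L[(f-\delta)_+]$, and put $b'=r_\delta(f)$. Lemma \ref{room} (ii), with $\gamma=1/2$, gives $\frac12\beta M\widehat x\leq\widehat{b'}$.

Now apply ($*$) to $(n+1)Mx'\ll(n+1)Mx_1$ and $b'$. We get $c'\in\her(b')^+$ and $\epsilon>0$ such that $[c']\leq(n+1)^2Mx_1$, and such that $y_0=[(c'-\epsilon)_+]$ satisfies $M\widehat{x'}\leq\widehat y_0$. Put
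\[
b''=(\epsilon-c')_+b'(\epsilon-c')_+,\qquad y_1=[b'']+[(f-\delta)_+].
\]
The elements $(c'-\epsilon)_+$, $b''$ and $(f-\delta)_+$ of $\her(b)$ are pairwise orthogonal, so $y_0+y_1\leq y$. Let $\rho$ be a functional with $\rho(y_1)<\infty$. Then $\rho(x_1)<\infty$, because $x_1\leq Ly_1$. By Lemma \ref{room} (i),
\[
\tfrac12\beta M\rho(x_1)\leq\rho([b'])\leq\rho(y_1)+(n+1)^2M\rho(x_1).
\]
Hence $M\rho(x')\leq\rho(y_1)$, and the claim is proved.

Suppose that $\alpha\widehat x\leq\widehat y$ and $x'\ll x$. Interpolating between $x'$ and $x$, and using the claim $n$ times, we find $y_0+\dots+y_n\leq y$ with $2\widehat{x'}\leq\widehat y_i$ for all $i$. By (F2), $x'\leq y$. Thus $x\leq y$.
\end{proof}

From here through Proposition \ref{lift}, $D$ is a C$^*$-algebra of finite nuclear dimension and $p,q\in M(D)$ are projections with $p+q=1$. We assume that $pDp$ and $qDq$ have strictly positive elements $a$ and $b$ with $[a]\leq_s[b]$. Thus $b$ is full in $D$, and $\widehat a\leq\gamma\widehat b$ for some $\gamma\in(0,1)$. Let
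\[
\M=\begin{cases}qM(D)p&\text{if }[a]\ll\infty[b],\\ qDp&\text{otherwise.}\end{cases}
\]
Multipliers will be needed only for Theorem \ref{cancel}. These assumptions pass to quotients of $D$, and $\M$ maps into the corresponding space for the quotient.

For $v\in\M$ and $\pi\in\Irr(D)$, put
\[
\mu_\pi(v)=\inf\{\|\pi(v^*)\xi\|:\pi(q)\xi=\xi,\ \|\xi\|=1\}=\|v\|-\big\|\pi(\|v\|q-|v^*|)\big\|.
\]
This is upper semicontinuous in $\pi$, and $|\mu_\pi(v)-\mu_\pi(w)|\leq\|\pi(v-w)\|$. Call $v$ \emph{proper} if $\mu_\pi(v)=0$ for all $\pi$. Equivalently, $vv^*$ is a nowhere invertible multiplier of $qDq$. Norm limits and right multiples of proper elements are proper. For a positive contraction $u\in qDq$ we have
\begin{equation}\label{mu}
\mu_\pi((1-u)v)\leq\mu_\pi(v),\qquad\text{and}\qquad\mu_\pi((1-u)v)=0\ \text{ if }\|\pi(u)\|=1.
\end{equation}
The second assertion is clear. For the first we may assume that $\|\pi(u)\|<1$, and test on the vectors $\pi(1-u)^{-1}\xi$, which have norm at least $\|\xi\|$.

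\begin{lemma}\label{proper}
Let $J$ be an ideal of $D$. Let $v,v'\in\M$, with $v'$ proper and $v-v'\in D$. If $v$ is proper modulo $J$, then there is a proper $w\in v+qJp$ with $\|w-v\|\leq4\|v-v'\|$.
\end{lemma}

\begin{proof}
We may assume that $v\neq v'$. Put $t_k=2^{-k}\|v-v'\|$ and $v_0=v$. We construct $v_k\in v+qJp$ with $\sup_\pi\mu_\pi(v_k)\leq t_k$ and $\|v_{k+1}-v_k\|\leq2t_k$. Their limit is the required $w$.

Given $v_k$, the set $Z=\{\pi:\mu_\pi(v_k)\geq t_{k+1}\}$ is closed and contained in $\{\pi:\|\pi(v_k-v')\|\geq t_{k+1}\}$. So it is compact. No $\pi\in Z$ vanishes on $J$, and no $\pi$ at all vanishes on $r=r_{2t_k}(|v_k^*|)$. Hence no $\pi\in Z$ vanishes on $J\cap\her(r)$. By compactness and functional calculus, there is a positive contraction $u\in J\cap\her(r)$ with $\|\pi(u)\|=1$ for all $\pi\in Z$. By \eqref{mu} and Lemma \ref{room} (i), we may take $v_{k+1}=(1-u)v_k$.
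\end{proof}

\begin{definition}
An ideal $I$ of $D$ is flexible if the following holds. For every proper $v\in\M$, every $c\in(pM(D)p)^+$ with $c-|v|\in I$, and every $\epsilon>0$, there is a proper $w\in v+qIp$ such that
\[
|w|=c\qquad\text{and}\qquad\|w-v\|\leq\big\|c-|v|\big\|+\epsilon.
\]
\end{definition}

We shall use the following elementary fact. If $z\in M(D)$, $d\in M(D)^+$, and $zz^*$ is bounded by a multiple of $d$, then
\begin{equation}\label{range}
zJ\subseteq\overline{dJ}\quad\text{for every ideal }J.
\end{equation}

\begin{lemma}\label{large}
Let $\alpha$ be the constant of Proposition \ref{alpha} for $D$, and let $N\geq2\alpha/(1-\gamma)$ be an integer. Let $J$ be an ideal such that $\rank\pi(q)\geq N$ for all $\pi\in\Irr(D)$ with $\pi(J)\neq0$. Then $J$ is flexible.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $v\in\M$ be proper, $e\in(pJp)^+$, and $\eta>0$. We show that there are a proper $v'\in v+qJp$ and $z\in\overline{De}$ with
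\begin{equation}\label{add}
\|v'^*v'-v^*v-e\|<\eta,\qquad\|v'-v-z\|<\eta.
\end{equation}

Suppose first that $N[e]\leq[b]$. Let $\delta>0$ and $r=r_\delta(|v^*|)$. We have $[s_\delta(|v^*|)]\leq[v^*bv]\leq[a]$. By the definition of $\M$, Lemma \ref{room} (ii) applies, and gives $2\alpha\widehat e\leq(1-\gamma)\widehat b\leq\widehat r$. So $2[e]\leq[r]$ by Proposition \ref{alpha}. Apply (F3) with $\delta/2$, and cut down by a further $\delta/2$. We obtain $z_1,z_2\in qJp$ and a positive contraction $u\in J\cap\her(r)$ with
\[
z_i^*z_i=(e-\delta)_+,\qquad z_1^*z_2=0,\qquad uz_i=z_i.
\]
Put $v'=(1-u)v+z_1$ and $z=z_1$. Then $v'^*v'=v^*(1-u)^2v+(e-\delta)_+$ and $\|uv\|\leq\delta$. So \eqref{add} holds for small $\delta$. If $\pi(z_2)\neq0$, then $\mu_\pi(v')=0$ because $v'^*z_2=0$. If $\pi(z_2)=0$, then $\pi(z_1)=0$, and $\mu_\pi(v')=0$ by \eqref{mu}. Thus $v'$ is proper.

Now let $e$ be arbitrary. If $\pi(J)\neq0$, then $\pi(qJq)$ acts irreducibly on a space of dimension at least $N$. By Glimm's lemma and the projectivity of $C_0(0,1]\otimes M_N$ (see \cite{Lor}), there is a $*$-homomorphism $C_0(0,1]\otimes M_N\to qJq$ not annihilated by $\pi$. Hence the elements $f\in J^+$ with $N[f]\leq[b]$ generate $J$ as an ideal. So $e$ is a limit of finite sums of elements $t^*ft$ with $f$ of this kind. Multiplying on both sides by a small power of $e$, we approximate $e$ by finite sums $\sum_le_l$ with $e_l\in\her(e)^+$ and $N[e_l]\leq[b]$. Apply the first case to the $e_l$ in succession, with small enough tolerances, and let $z$ be the sum of the resulting elements of $\overline{De_l}\subseteq\overline{De}$.

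\emph{Step 2.} Let $v,c,\epsilon$ be as in the definition of flexibility. We find a proper $w\in v+qJp$ with
\begin{equation}\label{approx}
\big\|c-|w|\big\|<\epsilon,\qquad\|w-v\|\leq\big\|c-|v|\big\|+5\epsilon.
\end{equation}
We may assume that $c\neq|v|$. Let $h\in pJp$ be the absolute value of $c-|v|$, scaled to have norm one. Put
\[
k=(\epsilon p-|v|)_+,\qquad e=khk,\qquad d=(v^*v+e)^{1/2}.
\]
Then $\|e\|\leq\epsilon^2$, $d-|v|\in J$, and $\|d-|v|\|\leq\epsilon$. By \eqref{range}, the closed right ideal $\overline{dJ}$ contains $|v|J$, $(\epsilon p-k)J$ and $kh^{1/2}J$. So it contains $\epsilon h=(\epsilon p-k)h+kh$, and hence $c-|v|$. It also contains $|v|-d\in\overline{(|v|-d)J}$. Therefore we can choose $t\in pJp$ with $dt$ as close as we like to $c-d$.

Having chosen $t$, take $v'$ and $z$ as in \eqref{add}, with $\eta$ very small. Let $\chi\in D^{**}$ be the spectral projection of $|v|$ for $[0,\epsilon]$. Since $z=z\chi$,
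\[
\|v'-v\|\leq\|v'\chi\|+\|v\chi\|+2\eta\leq(2\epsilon^2+\eta)^{1/2}+\epsilon+2\eta\leq3\epsilon.
\]
The element $w=v'(p+t)$ is proper and lies in $v+qJp$. As $\eta\to0$, we have $|w|\to|d+dt|$ and $\|w-v'\|=\|v't\|\to\|dt\|$. Since $\|c-d\|\leq\|c-|v|\|+\epsilon$, suitable choices of $t$ and then $\eta$ give \eqref{approx}.

\emph{Step 3.} In Step 2 we again have $c-|w|\in J$. Repeating Step 2 with summable tolerances gives a Cauchy sequence. If the sum of the tolerances is small enough, its limit is as required.
\end{proof}

The $s$-dimensional irreducible representations of a C$^*$-algebra $B$ form a locally compact Hausdorff space $\Irr_s(B)$, which is the spectrum of an $s$-homogeneous subquotient. A homogeneous algebra is the algebra of $C_0$-sections of a locally trivial bundle of matrix algebras \cite{Fell}. Let $d_s(B)$ be the supremum of the covering dimensions of the compact subsets of $\Irr_s(B)$. Each such subset is a finite union of compact sets $K$ for which $C(K,M_s)$ is a subquotient of $B$. So (F1) and the sum and product theorems for covering dimension give
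\begin{equation}\label{dim}
d_s(C(B^j,B))\leq n+j\quad\text{if $B$ has nuclear dimension at most $n$.}
\end{equation}

Consider the following condition on an ideal $I$ of $D$:
\begin{itemize}
\item[(G)] for all $s$ and all $\pi\in\Irr_s(D)$ with $\pi(I)\neq0$ and $\pi(p)\neq0$,
\[
d_s(D)\leq2\big(\rank\pi(q)-\rank\pi(p)\big)+1.
\]
\end{itemize}
It passes to smaller ideals and to quotients.

\begin{lemma}\label{homog}
A homogeneous ideal $I$ satisfying (G) is flexible.
\end{lemma}

\begin{proof}
Let $v$ and $c$ be given. We may replace $I$ by the ideal generated by $c-|v|$. Then $U=\Irr(I)$ is $\sigma$-compact and $p$ vanishes nowhere on $U$. Elements of $M(D)$ define bounded continuous sections over $U$. Cover $U$ by countably many compact sets $K$ over which $qIp$ becomes $C(K,M_{l\times k})$, where $k$ and $l$ are the ranks of $p$ and $q$ on $K$. We have $k<l$, since $\widehat a\leq\gamma\widehat b$.

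The non-injective $l\times k$ matrices form a closed set, which is a finite union of submanifolds of real codimension at least $2(l-k+1)>\dim K$. By a partition of unity, any map $K\to M_{l\times k}$ is close to one with values in finitely many affine simplices of dimension at most $\dim K$. Almost every translate of the latter map takes only injective values. The restriction map $qIp\to C(K,M_{l\times k})$ is open. So the $z\in qIp$ for which $v+z$ is injective at every point of $K$ form a dense open set. By Baire's theorem there are arbitrarily small $z\in qIp$ such that $v'=v+z$ is injective at every point of $U$.

The pointwise polar part $V=v'|v'|^{-1}$ is a bounded continuous section over $U$. As $c-|v'|\in pIp$, we can set
\[
w=v'+V(c-|v'|)\in v+qIp.
\]
The element $w^*w-c^2$ lies in $I$ and vanishes on $U$, so $|w|=c$. Also $\|w-v\|\leq\|z\|+\|c-|v'|\|$, which gives the estimate for small $z$. Finally, $\mu_\pi(w)=0$ on $U$ because $k<l$, and $\pi(w)=\pi(v)$ off $U$. So $w$ is proper.
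\end{proof}

\begin{lemma}\label{ext}
Let $J\subseteq I$ be ideals. If $J$ is flexible in $D$ and $I/J$ is flexible in $D/J$, then $I$ is flexible in $D$.
\end{lemma}

\begin{proof}
Let $v,c,\epsilon$ be given, and put $c_t=(1-t)|v|+tc$ for $0<t<1$. By the flexibility of $I/J$, there are $z_t\in qIp$, with $z_t\to0$ as $t\to0$, such that $v+z_t$ is proper and has absolute value $c_t$ modulo $J$. Lemma \ref{proper} gives proper elements $v_t\in v+z_t+qJp$ with $v_t\to v$. Then $c_t-|v_t|$ belongs to $J$ and tends to $0$. The flexibility of $J$ gives proper elements $w_t\in v+qIp$ with $|w_t|=c_t$ and $w_t\to v$. Fix $t$ with $\|w_t-v\|<\epsilon$.

Since $c\leq c_t/t$ and $c-c_t\in I$, \eqref{range} shows that $c-c_t\in\overline{c_tI}$. Choose $u_k\in pIp$ with $c_tu_k\to c-c_t$. As $\|w_tu\|=\|c_tu\|$ for all $u$, the elements $w_t(p+u_k)$ converge to a proper $w\in v+qIp$. It satisfies $|w|=c$ and $\|w-w_t\|=\|c-c_t\|\leq\|c-|v|\|$.
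\end{proof}

\begin{proposition}\label{lift}
Every ideal $I$ of $D$ satisfying (G) is flexible.
\end{proposition}

\begin{proof}
Let $I_s$ be the intersection of $I$ with the kernels of all irreducible representations of dimension at most $s$, so that $I_0=I$. Let $N$ be as in Lemma \ref{large}. Since $\rank\pi(p)\leq\rank\pi(q)$ for all $\pi$, that lemma shows that $I_{2N}$ is flexible. The ideal $I_{s-1}/I_s$ of $D/I_s$ is zero or $s$-homogeneous, so it is flexible by Lemma \ref{homog}. Now apply Lemma \ref{ext} $2N$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is the case $I=A\otimes\K$ of (ii), since $\Emb(0,0)$ is a point. To prove (ii), we replace $A$ by $A\otimes\K$ and assume that $\|a\|\leq1$. Put
\[
C=C(B^j,A),\qquad I'=C_0(B^j\setminus\partial B^j,I),
\]
where $\partial B^0=\varnothing$. Regard $a$ and $b$ as constant functions. From now on, bars denote images in $C/I'$.

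The algebra $C/I'$ is the pullback of $C(B^j,A/I)$ and $C(\partial B^j,A)$ over $C(\partial B^j,A/I)$. So the two given maps define an element $\bar v\in C/I'$ with $\bar v^*\bar v=\bar a$ and $\bar v\bar v^*\in\her(\bar b)$. Every irreducible representation of the pullback factors through a point evaluation of one of its two components. Hence $\bar v\bar v^*$ is nowhere invertible. It suffices to lift $\bar v$ to some $w\in C$ such that $w^*w=a$ and $ww^*$ is a nowhere invertible element of $\her(b)\subseteq C$.

For $k\geq0$ let $c_k=(a^{1/2}-2^{-k})_+$ and $D_k=\her(c_k\oplus b)\subseteq M_2(C)$. Let $p,q$ be the diagonal matrix units, so that $qD_kp=\overline{bCc_k}$. These spaces increase with $k$, and the notion of properness does not depend on $k$. We have $[c_k]\leq_s[b]$. By \eqref{dim}, $d_s(D_k)\leq n+j\leq2g+1$. So by \eqref{gap} the ideal $D_k\cap M_2(I')$ satisfies (G), and it is flexible.

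Let $\bar v_k=\bar vf_k(\bar a)$, where $f_k(t)=(1-2^{-k}t^{-1/2})_+$ and $f_k(0)=0$. Then $\bar v_k$ is proper, $|\bar v_k|=\bar c_k$, $\|\bar v_{k+1}-\bar v_k\|\leq2^{-k}$, and $\bar v_k\to\bar v$. We construct proper lifts $w_k\in qD_kp$ of $\bar v_k$ with $|w_k|=c_k$, starting from $w_0=0$.

Given $w_k$, add to it a lift in $qD_{k+1}p$ of $\bar v_{k+1}-\bar v_k$ of norm at most $2^{-k}$. Lemma \ref{proper} then gives a proper lift $v'\in qD_{k+1}p$ of $\bar v_{k+1}$ with $\|v'-w_k\|\leq5\cdot2^{-k}$. We have $c_{k+1}-|v'|\in I'$ and
\[
\big\|c_{k+1}-|v'|\big\|\leq2^{-k}+\|w_k^*w_k-v'^*v'\|^{1/2}\leq7\cdot2^{-k/2}.
\]
Flexibility gives $w_{k+1}$ with $\|w_{k+1}-v'\|\leq8\cdot2^{-k/2}$. The sequence $(w_k)$ is Cauchy, and its limit is the desired $w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mcomp}]
Let $b=\bigoplus_ib_i$, so that $[a]\leq_s[b]$. Suppose that $\rank\pi(b)<\infty$ and $k=\rank\pi(a)\geq1$. Then $k$ is finite and $\rank\pi(b_i)\geq k+1$ for all $i$. So $\rank\pi(b)\geq(m+1)(k+1)\geq k+2m+1$. Apply Theorem \ref{main} with $g=2m+1$. For $m=\lfloor n/4\rfloor$ we have $4m+2-n\geq-1$.
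\end{proof}

\begin{remark}
The constants are optimal. Let $g\geq1$ and $A=C(S^n)$. If $n\leq2g+1$, then $\Emb(1,1_{g+1})=C(S^n,S^{2g+1})$. This is not $(2g-n+1)$-connected, because $\pi_{2g+1}(S^{2g+1})\neq0$. If $n=2g+2$ and $b$ is a bundle of rank $g+1$ with non-zero Euler class, then $\Emb(1,b)$ is empty.

Over $(S^4)^{m+1}$, let $y_0,\dots,y_m$ be the pullbacks, along the coordinate maps, of a rank two bundle on $S^4$ with non-zero Euler class. Then $4[1]\leq3y_i$ for each $i$, while $\sum_iy_i$ has non-zero Euler class. So $m$-comparison fails in nuclear dimension $4m+4$.
\end{remark}

\begin{remark}\label{pi}
Let $Q$ be simple and unital, of finite nuclear dimension, with $[1]\leq_s[1]$. Then $\alpha\widehat1\leq\widehat y$ for every non-zero $y\in Cu(Q)$. So $Q$ is purely infinite, by Proposition \ref{alpha}. Now suppose, in Theorem \ref{main}, that $v^*v=a$, $vv^*\in\her(b)$, and $vv^*$ is invertible in some irreducible representation of $\her(b)$. Then $vv^*$ is invertible in a simple unital quotient $Q$ of $\her(b)$, and $[1]\leq_s[1]$ in $Cu(Q)$. This justifies the comment preceding the theorem. The condition cannot be dropped for $A=\mathcal O_2$ and $a=b=1$, since the unitaries form a proper closed and open subset of the isometries.
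\end{remark}

\begin{remark}
Part (ii) also locates the obstructions outside the range of (i). Suppose that $(k+1)[a]\leq k[b]$, and take any $g$. Let $I$ be the intersection of the kernels of the irreducible representations with $\rank\pi(b)<(k+1)g$. Then (ii) applies, and $\her(\bar a\oplus\bar b)$ is subhomogeneous. Letting $g$ grow, we see that non-emptiness and each homotopy group of $\Emb(a,b)$ are determined in a subhomogeneous quotient of $\her(a\oplus b)$. We do not know whether $n$-comparison alone implies this, or Proposition \ref{alpha}.
\end{remark}

\section{Cancellation and stable rank}

Homotopies between embeddings allow us to compare Cuntz classes that have no gap between them, either in rank or in trace. For $x=[a]$, let us write $\rank_\pi x=\rank\pi(a)$.

\begin{theorem}\label{cancel}
Let $A$ have nuclear dimension at most $n$, and let $x,y,z\in Cu(A)$ satisfy $x+z\ll y+z$. Suppose that $\rank_\pi x\geq1$ and $\rank_\pi y\geq\max(1,n/2)$ for every irreducible $\pi$ with $\rank_\pi z\neq0$. Then $x\leq y$.
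\end{theorem}

\begin{proof}
Assume that $A$ is stable, and write $x=[e]$, $y=[f]$, $z=[h]$. Choose $\delta>0$ with $x+z\leq y+[(h-3\delta)_+]$. The rank hypotheses give $z\leq\infty x$ and $z\leq\infty y$. Hence $[(h-\delta)_+]\leq Ly$ for some $L$, and $[(h-\delta)_+]\leq\infty[(e-\epsilon)_+]$ for all small $\epsilon>0$. Fix such an $\epsilon$ and consider the Hilbert modules
\[
E=\overline{(e-\epsilon)_+A},\quad F=\overline{fA},\quad G=\overline{(h-\delta)_+A},\quad G'=\overline{(h-3\delta)_+A}.
\]
By (F3) there is an isometric module map $T\colon E\oplus G\to F\oplus G'$. Let $k\in\K(G)$ be a positive contraction acting as the identity on $G'$. Let $S_0\colon G\to F\oplus G$ be the inclusion, and set
\[
S_1=Tk^{1/2}+S_0(1-k)^{1/2}.
\]
The second summand has range orthogonal to $F\oplus G'$. So $S_1$ is an isometry with range orthogonal to $T(E)$. Moreover, $S_1-S_0$ is compact, so $S_1$ is adjointable.

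Let $D_0=\K(G\oplus(F\oplus G))$, which is a hereditary subalgebra of $M_3(A)$. Let $p$ and $q$ be the projections onto $G$ and $F\oplus G$, and put $a=(h-\delta)_+$ and $b=f\oplus a$. Then $(L+1)[a]\leq L[b]$ and $[a]\ll\infty[b]$. These relations persist in $D=C([0,1],D_0)$. Both $S_0$ and $S_1$ are proper, because $F$ and $E$ are non-zero in every irreducible representation in which $G$ is non-zero. By \eqref{dim}, $d_s(D)\leq n+1$. So the ideal $I=C_0((0,1),D_0)$ satisfies (G).

Apply Lemma \ref{proper} to the path $(1-t)S_0+tS_1$ and the constant path $S_0$. Then apply Proposition \ref{lift} with $c=p$. We obtain a norm continuous path of adjointable isometries from $S_0$ to $S_1$. Hence $1-S_0S_0^*$ and $1-S_1S_1^*$ are unitarily equivalent. The first has range $F$, and the range of the second contains $T(E)$. Thus $[(e-\epsilon)_+]\leq y$ for all small $\epsilon$, and $x\leq y$.
\end{proof}

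For $n\geq5$ the bound $n/2$ cannot be lowered. Indeed, let $g=\lceil n/2\rceil-1$. Since $\pi_{2g}(U(g))=\mathbb Z/g!$, the sphere $S^{2g+1}$ carries a non-trivial, stably trivial bundle of rank $g$.

\begin{corollary}\label{unit}
Let $A$ be unital, of nuclear dimension at most $n$, and with no irreducible representations of dimension less than $r$. For $k\geq1$, the natural map $\pi_j(U_k(A))\to K_{j+1}(A)$ is surjective for $j\leq2kr-n$ and bijective for $j<2kr-n$.
\end{corollary}

\begin{proof}
For $l\geq k$, taking the last column defines a fibration of $U_{l+1}(A)$ over a union of components of $\Emb(1,1_{l+1})$, with fibre $U_l(A)$. By Theorem \ref{main}, $\Emb(1,1_{l+1})$ is $(2lr-n)$-connected. Now use the long exact homotopy sequence and $\varinjlim_l\pi_j(U_l(A))=K_{j+1}(A)$.
\end{proof}

In particular, $U(A)/U_0(A)\cong K_1(A)$ for every unital $A$ of nuclear dimension at most one. If $A$ has finite nuclear dimension and no finite dimensional irreducible representations, then all the maps in Corollary \ref{unit} are bijective. Jiang \cite{Jia} proved this conclusion for $\mathcal Z$-stable algebras, and Toms \cite{Toms2} showed that it can fail for simple nuclear ones. It follows that properly infinite algebras of finite nuclear dimension are $K_1$-injective, which answers the question of Blanchard, Rohde and R\o rdam \cite{BRR} for this class.

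Finally, the norm estimate in Proposition \ref{lift} determines the stable rank, up to the distinction between $1$ and $2$. The answer has the form found by Brown \cite{Bro} for CCR algebras.

\begin{corollary}
Let $A$ be unital and of nuclear dimension at most $n$. If $A$ has a purely infinite simple quotient, then $\sr(A)=\infty$. Otherwise, for every $m\geq2$,
\[
\sr(A)\leq m\iff d_s(A)\leq2s(m-1)+1\ \text{ for all }s.
\]
In the latter case $\sr(A)\leq\max(2,\lfloor n/2\rfloor+1)$.
\end{corollary}

\begin{proof}
By \cite{Rie}, the stable rank does not increase on passing to ideals and quotients, and it is infinite for properly infinite algebras. Also $\sr(C(K,M_s))\leq m$ if and only if $\dim K\leq2s(m-1)+1$. This gives the first assertion and the forward implication.

For the converse take $D=M_{m+1}(A)$, $p=1\oplus0_m$ and $q=0\oplus1_m$, so that $\M=A^m$. The inequalities say that $D$ satisfies (G). Every $v\in A^m$ is proper: otherwise $m[1]\leq[1]$ in a simple quotient of $A$, which would be purely infinite by Remark \ref{pi}. Proposition \ref{lift} gives $w\in A^m$ with $|w|=|v|+\epsilon$ and $\|w-v\|\leq2\epsilon$. So the left invertible columns are dense in $A^m$, that is, $\sr(A)\leq m$. The last assertion follows from \eqref{dim}.
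\end{proof}

\begin{thebibliography}{99}

\bibitem{APTV} R. Antoine, F. Perera, H. Thiel and E. Vilalta, \emph{Pure C$^*$-algebras}, arXiv:2406.11052.

\bibitem{BRR} E. Blanchard, R. Rohde and M. R\o rdam, \emph{Properly infinite $C(X)$-algebras and $K_1$-injectivity}, J. Noncommut. Geom. 2 (2008).

\bibitem{Bro} L. G. Brown, \emph{On higher real and stable ranks for CCR C$^*$-algebras}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{CEI} K. T. Coward, G. A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C$^*$-algebras}, J. Reine Angew. Math. 623 (2008).

\bibitem{Fell} J. M. G. Fell, \emph{The structure of algebras of operator fields}, Acta Math. 106 (1961).

\bibitem{Jia} X. Jiang, \emph{Nonstable K-theory for $\mathcal Z$-stable C$^*$-algebras}, arXiv:math/9707228.

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence C$^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

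\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004).

\bibitem{Lor} T. A. Loring, \emph{Lifting solutions to perturbing problems in C$^*$-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

\bibitem{OAI} OpenAI, \emph{Weak pure infiniteness and $\mathcal O_\infty$ absorption}, preprint, 2026, github.com/openai/math.

\bibitem{OPR} E. Ortega, F. Perera and M. R\o rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a C$^*$-algebra}, Int. Math. Res. Not. (2012).

\bibitem{Phi} N. C. Phillips, \emph{Recursive subhomogeneous algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Rie} M. A. Rieffel, \emph{Dimension and stable rank in the K-theory of C$^*$-algebras}, Proc. London Math. Soc. 46 (1983).

\bibitem{Rob} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011); arXiv:1002.2180.

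\bibitem{RT1} L. Robert and A. Tikuisis, \emph{Hilbert C$^*$-modules over a commutative C$^*$-algebra}, Proc. London Math. Soc. 102 (2011).

\bibitem{RT2} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\mathcal Z$-stability of non-simple C$^*$-algebras}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{Ror1} M. R\o rdam, \emph{On the structure of simple C$^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992).

\bibitem{Ror2} M. R\o rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing C$^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Toms} A. S. Toms, \emph{Comparison theory and smooth minimal C$^*$-dynamics}, Comm. Math. Phys. 289 (2009).

\bibitem{Toms2} A. S. Toms, \emph{A simple C$^*$-algebra which is not $K_1$-injective}, arXiv:2609.09535.

\bibitem{TW} A. S. Toms and W. Winter, \emph{The Elliott conjecture for Villadsen algebras of the first type}, J. Funct. Anal. 256 (2009).

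\bibitem{Win} W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure C$^*$-algebras}, Invent. Math. 187 (2012).

\bibitem{WZ2} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).

\bibitem{WZ1} W. Winter and J. Zacharias, \emph{The nuclear dimension of C$^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
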